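\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

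\title[Uniform boundedness for regular affine automorphisms]
{Uniform boundedness for regular affine automorphisms of $\af^n$
over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The height inequality of Kawaguchi and Lee shows that a regular affine
automorphism has finitely many periodic points over a number field, and
their number is expected to be uniformly bounded. We prove uniform
boundedness over function fields of characteristic zero, in every
dimension. Apart from isotrivial subvarieties of bounded degree, the
number of rational points of canonical height zero is bounded in terms
of the dimension, the degree and the gonality. For the proof we show
that every foliation invariant under a regular affine automorphism has
algebraic leaves.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an automorphism of $\af^n$ of degree $d\ge2$, and let $d'$ be
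the degree of $f^{-1}$. Write $I^+$ and $I^-$ for the indeterminacy loci
of $f$ and $f^{-1}$ in $\pp^n$. Following Sibony \cite{Sib}, we call $f$
\emph{regular} if $I^+\cap I^-=\emptyset$. The following inequality is due
to Kawaguchi \cite{K1} for $n=2$, and to Lee \cite{Lee} and Kawaguchi
\cite{K2} in general.

\begin{thm}
If $f$ is a regular affine automorphism over $\overline\qq$, then
\[
 \frac1d\,h(f(P))+\frac1{d'}\,h(f^{-1}(P))
 \ge\Bigl(1+\frac1{dd'}\Bigr)h(P)-O(1).
\]
\end{thm}

It yields a canonical height, and it shows that $f$ has finitely many
periodic points over each number field. As in the conjecture of Morton
and Silverman \cite{MS}, one would like a bound for their number which
does not depend on the coefficients of $f$.

We consider this problem over $K=k(B)$, where $B$ is a smooth projective
curve over an algebraically closed field $k$ of characteristic zero.
Here even finiteness is not formal, because sets of bounded height are
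infinite. Ingram \cite{In} gave bounds for H\'enon maps which depend on
the number of places of bad reduction, and Gauthier and Vigny \cite{GV}
proved the following.

\begin{thm}
A non-isotrivial regular automorphism of $\af^2$ over a complex function
field has finitely many rational points of canonical height zero.
\end{thm}

Uniform bounds over function fields were obtained for $z^d+c$ by Doyle
and Poonen \cite{DP}, and for abelian varieties by Looper and Yap
\cite{LY}; see also \cite{GG,JX}. In this paper we prove such a bound for
all regular affine automorphisms.

\begin{df}
A point $x\in\af^n(K)$ has \emph{bounded orbit} if $h(f^m(x))$ is bounded
for $m\in\zz$. A periodic subvariety $Z$ is \emph{isotrivial} if, for some
$m\ge1$, the pair $(Z,f^m)$ is birationally conjugate over $\overline K$ to a
pair defined over $k$.
\end{df}

The points of bounded orbit are the points of canonical height zero.
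They include the periodic points.

\begin{thm}\label{main}
For all $n,d,g$ there is a constant $C=C(n,d,g)$ with the following
property. Let $B$ have gonality at most $g$, and let $f$ be a regular
automorphism of $\af^n_K$ of degree $d$. Then the points of $\af^n(K)$ of
bounded orbit lie in an $f$-invariant closed set of total degree at most
$C$, all of whose components of positive dimension are isotrivial.
\end{thm}

Put $p=\dim I^-+1$ and $q=\dim I^++1$, so that $p+q=n$. We will see that
the dimension of a periodic subvariety is divisible by $n/\gcd(p,q)$.

\begin{cor}\label{cor}
If $f$ has no isotrivial periodic subvariety of positive dimension, then
$\af^n(K)$ contains at most $C(n,d,g)$ points of bounded orbit, and they
are all periodic. When $\gcd(p,q)=1$, for instance when $n$ is prime,
this applies to every non-isotrivial $f$.
\end{cor}

Our constant is not effective, and the problem over number fields
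remains open. The geometric part of the proof is the next theorem. For
$n=2$ it recovers Brunella's theorem \cite{Br} that H\'enon maps preserve
no algebraic foliation.

\begin{thm}\label{fol}
Let $Z$ be a subvariety of $\af^n$ invariant under a regular affine
automorphism $f$, in characteristic zero. Every $f$-invariant algebraic
foliation of codimension $c$ on $Z$ has $c$ algebraically independent
first integrals which are regular on the normalization of $Z$.
\end{thm}

Here is the plan. If Theorem~\ref{main} fails, then an ultraproduct of
counterexamples has a non-isotrivial periodic subvariety $Z$ with a dense
set of points of bounded orbit. We differentiate these points along $B$.
The derivatives are tangent to an invariant foliation of nonnegative
slope, and Theorem~\ref{fol} lets us control its normal bundle. The
result is a Vojta-type inequality for these points. A vanishing theorem
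then produces coordinates on $Z$ in which they have much smaller height.
This is absurd if the coordinates were optimal to begin with.

Several of these ideas have a history. Differentiating rational points
goes back to Manin, and was developed by Buium \cite{Bu}. Ultraproducts
with rescaled heights are the globally valued fields of \cite{BH}.
Lemmas~\ref{siu} and~\ref{equi} are versions of Siu's inequality, Zhang's
inequality \cite{Z} and Yuan's equidistribution theorem \cite{Y}. The
valuation of Lemma~\ref{val} is an eigenvaluation in the sense of
\cite{FJ}. We use Weil restriction to handle gonality, as in \cite{JSX}.

\section{Periodic Subvarieties and the Valuation at Infinity}\label{geom}

In this section $f$ is a regular automorphism over an algebraically
closed field $\Omega$ of characteristic zero, and $H$ is the hyperplane at
infinity. Let $F^\pm$ be the top degree parts of $f^{\pm1}$. Regularity says
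that $(F^+,F^-):\af^n\to\af^{2n}$ is finite. Since $F^-\circ F^+=0$, the map $f$
sends $H\smallsetminus I^+$ into $I^-$. So $f$ restricts to a morphism of $I^-$ which
pulls $\cO(1)$ back to $\cO(d)$, and $f^m$ is regular, with degrees $d^m,d'^m$ and
the same loci $I^\pm$. Every statement below has a counterpart for $f^{-1}$.

For a subvariety $W\subset\af^n$ with closure $\overline W\subset\pp^n$, put
\[
 a(W)=1+\dim(\overline W\cap I^-),\qquad b(W)=1+\dim(\overline W\cap I^+),
\]
where $\dim\emptyset=-1$. Let $H_m$ be the pull-back of $H$ by $f^m$. Intersection
numbers of these nef classes are computed on closures of graphs.

\begin{lem}\label{tube}
If $\dim W=w$ and $1\le a\le a(W)$, then for $m\ge1$,
\[
 \deg f^m(W)\ge d^{-a}\bigl(d^a/d'^{\,w-a}\bigr)^m .
\]
\end{lem}

\begin{proof}
Choose a component $E$ of $\overline W\cap H$ with $\dim(E\cap I^-)\ge a-1$. Then
$\dim f(E)\ge a-1$, so $(H_1^{a-1}H_0^{w-a}\cdot E)\ge1$. The effective divisor $H_m$
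contains $E$ with multiplicity at least $d^m$, and $H_m=d^{m-1}H_1$ on $E$.
Hence
\[
 d^{a(m-1)}\le(H_m^aH_0^{w-a}\cdot W)=(H_0^aH_{-m}^{w-a}\cdot f^m(W))
 \le d'^{\,m(w-a)}\deg f^m(W).\qedhere
\]
\end{proof}

\begin{lem}\label{ratio}
We have $p+q=n$ and $d^p=d'^q$. Suppose that $\dim W=w\ge1$ and that
$\deg f^m(W)$ is bounded for $m\in\zz$. Then
\[
 a(W)=wp/n,\qquad b(W)=wq/n,\qquad \deg f(W)=\deg W.
\]
In particular $w$ is divisible by $n/\gcd(p,q)\ge2$, and a periodic
subvariety contains no periodic hypersurface.
\end{lem}

\begin{proof}
Let $\alpha=\log d'/\log(dd')$. Lemma~\ref{tube} gives $a\le\alpha w$ and
$b\le(1-\alpha)w$ for every $f^m(W)$. The cone over a component of $\overline W\cap H$
has dimension $w$, and $(F^+,F^-)$ maps it finitely into the product of the
cones over $\overline{f(W)}\cap I^-$ and $\overline{f^{-1}(W)}\cap I^+$. So
$w\le a(f(W))+b(f^{-1}(W))$, and all these inequalities are equalities. The
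case $W=\af^n$ gives $\alpha=p/n$, $p+q=n$ and $d^p=d'^q$.

Let $a=a(W)$, $b=b(W)$ and $l,m\ge1$. Compose $a$ general linear forms with
$f^l$, and $b$ general linear forms with $f^{-m}$. The resulting polynomials
have no common zero on $\overline W\cap H$. Therefore
$(H_l^aH_{-m}^b\cdot W)=d^{la}d'^{\,mb}\deg W$. Now use
$(H_2^aH_{-1}^b\cdot W)=(H_1^aH_{-2}^b\cdot f(W))$ and $d^a=d'^b$.
\end{proof}

We now fix an invariant subvariety $Z$ of dimension $N\ge1$, and we put
$a=a(Z)$ and $b=b(Z)$. Let $X$ be the normalization of $\overline Z$, let $L$ be the
pull-back of $\cO(1)$, and let $X^\circ=\operatorname{Spec}R$ be the part of $X$ over $\af^n$.
The field $\FF=\Omega(X)$ has the automorphism $\sigma u=u\circ f$. Degrees of
divisors are taken with respect to $L$, and $\dv u$ is the divisor of $u$ on
$X^\circ$. The letter $E$ denotes a component of $X\smallsetminus X^\circ$, and $c_E$ is its
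multiplicity in the pull-back of $H$. For $P\in R$, put
\[
 \delta(P)=\max_E\frac{-\ord_EP}{c_E},\quad
 \delta^+(P)=\lim_m\frac{\delta(\sigma^mP)}{d^m},\quad
 \delta^-(P)=\lim_m\frac{\delta(\sigma^{-m}P)}{d'^m}.
\]
The limits exist because $\delta(\sigma P)\le d\,\delta(P)$ and $\delta(\sigma^{-1}P)\le d'\delta(P)$.
Note that $\delta^-(\sigma P)=\delta^-(P)/d'$. Also $\ord_E\sigma^mu=O(d^m)$ for $u\in\FF^*$, and
$\deg f^{m*}\Delta=O(d^m)$ for every divisor $\Delta$ on $X^\circ$.

\begin{lem}\label{north}
\begin{enumerate}
\item For every effective divisor $\Delta$ on $X^\circ$ and $j\ge1$,
\[
 \deg\Delta\le2^N\max\bigl(d^{-qj}\deg f^{qj*}\Delta,\ d'^{-pj}\deg f^{-pj*}\Delta\bigr).
\]
\item The spaces $\{P\in R:\delta^+(P),\delta^-(P)\le C\}$ have finite dimension.
\item We have $R^*=\Omega^*$, and $\Cl(X^\circ)$ is finitely generated. The class of
an effective divisor $\Delta$ in $\Cl(X^\circ)\otimes\mathbb R$ has norm $O(\deg\Delta)$.
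\end{enumerate}
\end{lem}

\begin{proof}
(1) Regularity gives $H_{pj}+H_{-qj}\ge d^{pj}H_0$, as divisors supported at
infinity. So $d^{pj(N-1)}\deg\Delta\le((H_{pj}+H_{-qj})^{N-1}\cdot\Delta)$. If $i\le a-1$, then
\[
 (H_{pj}^iH_{-qj}^{N-1-i}\cdot\Delta)=(H_{nj}^iH_0^{N-1-i}\cdot f^{qj*}\Delta)
 \le d^{nj(a-1)}\deg f^{qj*}\Delta,
\]
and $n(a-1)=p(N-1)-q$. If $i\ge a$, then $N-1-i\le b-1$, and the symmetric
estimate applies.

(2) For general $c\in\Omega$, the degree of $\dv(P-c)$ equals the degree of the
polar divisor of $P$ on $X$. By (1) this degree is bounded.

(3) The degree of the polar divisor is a norm on the lattice $R^*/\Omega^*$. By
(1), and by the bounds $O(d^m)$ and $O(d'^m)$ for the growth under $\sigma^{\pm m}$,
an eigenvalue of $\sigma$ on this lattice has modulus $d$ or $1/d'$. But it is
an algebraic unit. So the lattice is zero.

Next let $\widetilde X$ be a resolution of $X$, and suppose that its Albanese
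variety is not zero. The automorphism induced by $f$ has a nonzero nef
eigenclass, whose eigenvalue is an algebraic unit. The pull-back of this
class has positive degree, because $\widetilde X$ generates the Albanese variety.
Inequality (1) applies to pull-backs of general very ample divisors, and
so to nef classes. Again the eigenvalue is $d$ or $1/d'$, which is absurd.
Hence $\operatorname{Pic}\widetilde X$ is finitely generated. Since $L$ is big and nef, the
degree of the strict transform of $\Delta$ with respect to an ample class is
$O(\deg\Delta)$. This bounds the norm of its class.
\end{proof}

The map $f$ acts finitely on the preimage of $I^-$ in $X$. After replacing $f$
by an iterate, it fixes the generic point $\zeta$ of a component of dimension
$a-1$. Let $(\cO,\mathfrak m)$ be the local ring of $X$ at $\zeta$, and let $E_0$ be a
boundary component through $\zeta$. Let $z=1/\ell$, where $\ell$ is a linear form
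which does not vanish at $\zeta$. Then $z$ is a local equation of $H$, and
$\sigma z\in z^d\cO^*$. We put
\[
 \mathfrak U=\{u\in\FF^*:u^l\in z^{\zz}\cO^*\text{ for some }l\ge1\}.
\]

\begin{lem}\label{val}
\begin{enumerate}
\item The limit $\nu(u)=\lim_m\ord_{E_0}(\sigma^mu)/(c_{E_0}d^m)$ exists. It is a
valuation with ring $\bigcup_m\sigma^{-m}\cO$, and $\nu\circ\sigma=d\nu$.
\item There is $\epsilon_0>0$ such that every nonzero $P\in R$ with $\delta^-(P)<\epsilon_0$
lies in $\mathfrak U$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the closure of a component of $\dv P$ contains $\zeta$. Since
$d^a=d'^b$, Lemma~\ref{tube} gives $\deg\dv(\sigma^{-m}P)\ge d^{-a}d'^m$. Thus
$P\in\cO[1/z]^*$ whenever $\delta^-(P)$ is small enough.

Let $u=P/Q$ be nonconstant. For large $m$, all the $\sigma^m(P-cQ)$ with $c\in\Omega$
are units of $\cO[1/z]$. If $\sigma^mu:X\dashrightarrow\pp^1$ were not defined at $\zeta$, then by
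Zariski's main theorem the closure of its general fibre would contain
$\zeta$. So $\sigma^mu$ or its inverse lies in $\cO$, and $\bigcup\sigma^{-m}\cO$ is a valuation
ring.

Every boundary component through $\zeta$ is mapped onto the closure of $\zeta$,
so $\sigma\mathfrak m\subset\sqrt{z\cO}$. Also every $u\in\FF^*$ is moved into $\cO[1/z]^*$ by a power of
$\sigma$. Therefore the valuation has rank one. Normalize it by $\nu(z)=1$. Then
$\nu\circ\sigma=d\nu$, and comparing powers of $u$ with powers of $z$ gives the limit
formula.

The group $\cO[1/z]^*/\cO^*$ is finitely generated, and $\sigma$ acts on it. For $u$
in this group, the sequence in (1) is a convergent linear recurrence
sequence over $\qq$, so $\nu(u)\in\qq$. Hence $\sigma^{m_0}\cO[1/z]^*\subset\mathfrak U$ for some $m_0$.
Applying the first paragraph to $\sigma^{-m_0}P$ proves (2).
\end{proof}

\begin{lem}\label{poly}
Let $\EE\supset\Omega$ be a subfield which is algebraically closed in $\FF$, with
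$\sigma\EE=\EE$. Then $\EE$ is the fraction field of $R\cap\EE$.
\end{lem}

\begin{proof}
We may assume $\EE\ne\FF$. Let $W\subset\af^n_{\EE}$ be the locus over $\EE$ of the generic
point of $Z$. It is geometrically integral, its Chow coordinates generate
$\EE$, and $f(W)=\sigma(W)$. So Lemma~\ref{ratio} applies to $W$.

We first show that the components $A$ of $\overline W\cap I^-$ of top dimension are
defined over $\Omega$. Extend $\sigma$ to $\overline{\EE}$. Then $\sigma^{-1}f$ acts on the finite set
of these components. As $f$ is finite on $I^-$, we may assume that $A$ is
periodic, so $f^m(\sigma^{-m}A)=A$ for infinitely many $m$. Over the function
field $\EE/\Omega$, the morphism $f|_{I^-}$ multiplies the normalized height of a
subvariety by $d$. The $\sigma^{-m}A$ have bounded degree and are defined over
extensions of bounded degree, so their heights lie in a discrete set.
Hence $A$ has height zero, as claimed. The same holds for $I^+$.

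By the proof of Lemma~\ref{ratio}, the finite map $(F^+,F^-)$ sends the cone
over each component of $\overline W\cap H$ onto a product of two such constant
cones. So the support of $\overline W\cap H$ is defined over $\Omega$. Choose a linear
space $\Lambda\subset H$ over $\Omega$, of codimension $\dim W$ in $H$, which misses it.
Normalize the Chow form of $\overline W$ to take the value $1$ at $\Lambda$.

For a prime divisor $G$ of $X^\circ$, let $W_G$ be the affine part of the
specialization of $\overline W$ at $\ord_G$. If $\deg W_G=\deg W$, the specialization
has no component in $H$, so it misses $\Lambda$. Otherwise it meets $\Lambda$. Thus the
normalized Chow form has a pole along $G$ exactly when $\deg W_G<\deg W$.

Now $\sigma$ identifies $W_{f(G)}$ with $f(W_G)$. So the components of $W_G$ have
orbits of bounded degree, and $\deg W_{f(G)}=\deg W_G$ by Lemma~\ref{ratio}. The
poles therefore form an invariant hypersurface, which must be empty.
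Hence the normalized Chow coordinates lie in $R$.
\end{proof}

\section{Invariant Foliations}

In this section we prove Theorem~\ref{fol}. We may assume that $\Omega=\cc$, and
that Lemma~\ref{val} applies to both $f$ and $f^{-1}$. A foliation is a
subspace of the derivations of $\FF$ which is closed under brackets.

Let $\cF$ be an invariant foliation, and let $\EE$ be the field of first
integrals of its largest algebraically integrable subfoliation. Then
$\sigma\EE=\EE$, and $\cF$ is the pull-back of an invariant foliation $\cH$ of $\EE$
which has no nonzero algebraically integrable subfoliation
\cite[\S2]{LPT}. By Lemma~\ref{poly}, it is enough to show that $\cH=0$. We
assume that $\cH$ has rank $r>0$. We will use two known results.

\begin{thm}[\cite{CP}]\label{CP}
If a foliation on a smooth complex projective variety has no nonzero
algebraically integrable subfoliation, then its canonical class is
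pseudo-effective.
\end{thm}

\begin{thm}[\cite{DNT}]\label{DNT}
If the topological degree of a dominant rational self-map of a complex
projective manifold exceeds its other dynamical degrees, then its
repelling periodic points are Zariski dense.
\end{thm}

All absolute values below are non-archimedean and trivial on $\cc$. The
norm of an alternating $s$-derivation $\tau$ of $\EE$ is
\[
 \|\tau\|=\sup\bigl\{|\tau(u_1,\dots,u_s)|/|u_1\cdots u_s| : u_i\in\EE^*\bigr\}.
\]
It is finite for divisorial absolute values, among which we count the
trivial one. For $m\in\zz$, put $|u|_{E,m}=\exp(-\ord_E\sigma^mu)$. If $\tau$ spans a
$\sigma$-invariant line, write $\sigma^m\tau\sigma^{-m}=J_m\tau$. Then
\begin{equation}\label{cocycle}
 \|\tau\|_{E,m}=|J_m|_{E,0}\,\|\tau\|_{E,0}.
\end{equation}
This applies to a generator of the top exterior power of the
derivations, and $\ord_EJ_m=O(d^m)$ for $m\ge0$. Every derivation is a
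combination of contractions of this generator. So each derivation $v$ of
$\EE$ satisfies
\begin{equation}\label{bounded}
 \log\|v\|_{E,m}\le C_vd^m,\qquad\log\|v\|_{E,-m}\le C_vd'^m\qquad(m\ge0).
\end{equation}

\begin{lem}\label{psef}
Let $\tau$ generate $\bigwedge^r\cH$, and let $Y$ be a smooth affine model of $\EE$ on
which $\tau$ is regular and nowhere zero.
\begin{enumerate}
\item There is a constant $C_0$ with the following property. If $|\cdot|'$ is
divisorial and $|\cdot|'\ge|\cdot|_{E_0,m}$ on $\cO(Y)$, then
$\log\|\tau\|'\ge\log\|\tau\|_{E_0,m}-C_0$.
\item There are $w\ge1$, $c\in\cc^*$ and $g_0\in\FF^*$ with $J_1^w=c\,\sigma(g_0)/g_0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a divisorial valuation $\mu$ of $\EE$, let $o(\mu)$ be the order of $\tau$ along
the corresponding divisor, extended homogeneously in $\mu$. Then
$-o(\mu)\le\log\|\tau\|_\mu$. Put $D=-\sum_Go(\ord_G|_{\EE})\,G$, a divisor on $X^\circ$. We have
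$f^{m*}D=D-\dv J_m$. By \eqref{cocycle}, the number
\[
 C_0=\deg f^{m*}D+\sum_E\deg E\cdot\log\|\tau\|_{E,m}
\]
does not depend on $m$.

Fix finitely many divisorial valuations of $\EE$. Choose a smooth
projective model of $\EE$ on which they are divisors, as are all the
$\ord_G|_{\EE}$ and all prime divisors of $Y$. Let $A$ be an effective ample
divisor on it. By Theorem~\ref{CP}, for every rational $\eta>0$ there is
$g\in\EE^*\otimes\qq$ with $\mu(g)\ge o(\mu)-\eta\mu(A)$ for all divisors $\mu$ of the model.
In particular
\begin{equation}\label{gbound}
 \log|g|_\mu\le\log\|\tau\|_\mu+O(\eta)
\end{equation}
at the chosen valuations. Also $\Delta=\dv g+D+\eta A'$ is effective, where $A'$
is the pull-back of $A$ to $X^\circ$. For fixed $m$ we get
\begin{equation}\label{degDelta}
 0\le\deg f^{m*}\Delta
 =C_0+\sum_E\deg E\,\bigl(\log|g|_{E,m}-\log\|\tau\|_{E,m}\bigr)+O(\eta).
\end{equation}
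Together with \eqref{gbound}, this shows that $C_0\ge0$.

For (1), choose the valuations of $|\cdot|'$ and of all $|\cdot|_{E,m}$. The poles of
$g$ on $Y$ are bounded by $\eta A$, so $\log|g|_{E_0,m}\le\log|g|'+O(\eta)$. Insert this and
\eqref{gbound} in \eqref{degDelta}, and let $\eta\to0$.

For (2), take $m=qj$ and $m=-pj$. Then $\deg f^{m*}\Delta\le C_0+O(\eta)$. Let $\eta\to0$ and
then $j\to\infty$. Lemma~\ref{north} shows that $D$ is torsion in $\Cl(X^\circ)$, say
$wD+\dv g_0=0$. So $J_1^wg_0/\sigma(g_0)$ is a unit of $R$, hence a constant.
\end{proof}

Let $|\cdot|=e^{-\nu}$, and let $\bar u$ be the initial form of $u$ in the graded ring
of $\nu$. Choose $u_1,\dots,u_s\in\EE$ whose initial forms are a transcendence
basis for the graded ring of $\EE$. By taking powers and applying $\sigma^m$, we
may assume that $u_i\in z^{\zz}\cO^*$. For a derivation $v$, put
$\|v\|_u=\max_i|v(u_i)/u_i|\le\|v\|$.

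The next lemma is the key point. If $\|v\|_u<\|v\|$, we show that the flow of
$v$ can be followed on a disc larger than Lemma~\ref{psef} allows.

\begin{lem}\label{vertical}
For every $v\in\cH$ we have $\|v\|_u=\|v\|$.
\end{lem}

\begin{proof}
\emph{Step 1.} Choose $\theta\in(0,1)$ with $|\cdot|\le\theta$ on $\mathfrak m$. We claim that for every
derivation $v$ of $\EE$,
\begin{equation}\label{gap}
 |v(P)/P|\le\max(\theta\|v\|,\|v\|_u)\qquad\text{for all }P\in\mathfrak U\cap\EE.
\end{equation}
We may assume $P\in z^{\zz}\cO^*$. Take a homogeneous relation between $\bar P$ and
the $\bar u_i$, of least degree in $\bar P$, and divide it by one of its monomials.
We get a Laurent polynomial $Q(P,u)\in\mathfrak m$ whose monomials lie in $\cO^*$, and
$|P\,\partial Q/\partial P|=1$. Expanding $|v(Q)|\le\theta\|v\|$ gives \eqref{gap}.

\emph{Step 2.} By Lemma~\ref{poly}, there are generators $y_0,\dots,y_e\in R\cap\EE$
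of $\EE$ with $y_1,\dots,y_e$ a transcendence basis. Let $\Phi(y)=0$ be their
irreducible relation, and let $\Phi_0=\partial\Phi/\partial y_0$. After reordering, we may
normalize $\tau$ by $\tau(y_1,\dots,y_r)=1$. Choose a polynomial $h$ divisible by
$\Phi_0$ such that $\tau(y_I)=\Psi_I(y)/h(y)$, with polynomials $\Psi_I$, for all
$I\subset\{1,\dots,e\}$ of size $r$. Applying a power of $\sigma$ to all these data, we
may assume that $\delta^-<\epsilon_0/2$ on the $y_i$, on $h(y)$ and on $\Phi_0(y)$. Put
$Y=\operatorname{Spec}\cc[y,1/h(y)]$.

Suppose that $v\in\cH$ has $\|v\|_u<\|v\|$. Multiplying $v$ by an element of
$R\cap\EE$, we may assume that it preserves $R\cap\EE$. Let $v_l=\sigma^lv\sigma^{-l}\in\cH$. Then
\[
 \frac{\|v_l\|_{\sigma^lu}}{\|v_l\|}=\Bigl(\frac{\|v\|_u}{\|v\|}\Bigr)^{d^l},
 \qquad\delta^-(v_lP)\le\delta^-(P)+\frac{C_v}{d'^l},
\]
the second by \eqref{bounded}. Fix a large integer $M$, and replace $v$ by $v_l$
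with $l$ large in terms of $M$. By Lemma~\ref{val}, $v^j(y_i)\in\mathfrak U\cup\{0\}$ for all
$j\le M$. So \eqref{gap}, with the basis $\sigma^lu$, can be applied $M$ times.

The absolute values $|\cdot|_m=|\cdot|_{E_0,m}^{1/(c_{E_0}d^m)}$ converge pointwise to $|\cdot|$, and
$\liminf\|v\|_m\ge\|v\|$. Fix $\theta_1\in(\theta,1)$. For all large $m$ we obtain
\begin{equation}\label{tail}
 |v^My_i|_m\le\theta_1^M\|v\|_m^M|y_i|_m,\qquad
 |vP|_m\le\theta_1\|v\|_m|P|_m\quad\text{for }P=h(y),\Phi_0(y).
\end{equation}
In what follows, implied constants do not depend on $M$, $l$ or $m$.

\emph{Step 3.} Let $\widehat\EE$ be the completion for $|\cdot|_m$, and put $\rho=1/\|v\|_m$.
The flow $\exp(Tv):\EE\to\widehat\EE[[T]]$ is an isometric ring homomorphism for the
Gauss norm of radius $\rho$. Let $y_i(T)$ be the part of $\exp(Tv)y_i$ of degree
less than $M$. By \eqref{tail}, the rest has norm $O(\theta_1^M)$.

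Choose a small rational $\epsilon>0$, depending on $M$ but not on $m$. Then
passing from the radius $\rho$ to $\rho'=e^\epsilon\rho$ multiplies the norm of each of
our polynomials in $T$, which have degree $O(M)$, by at most $\theta_1^{-1/2}$. On
the closed disc of radius $\rho'$ we have $\Phi(y(T))=O(\theta_1^M)$. Moreover $h(y(T))$
and $\Phi_0(y(T))$ are dominated there by their constant terms.

By Hensel's lemma we can change $y_0(T)$ by $O(\theta_1^M)$ to get a homomorphism
$\varphi$ from $\cO(Y)$ to the Tate algebra of this disc, with $\varphi(y_i)=y_i(T)$ for
$i\ge1$. It is the identity modulo $T$. Let $|P|'$ be the Gauss norm of $\varphi(P)$.
Then $|\cdot|'\ge|\cdot|_m$ on $\cO(Y)$. Also $|\cdot|'$ is divisorial, since it is the
restriction of a divisorial absolute value on a finite extension of
$\EE(T)$.

The derivations $\partial_i=\partial/\partial y_i$, for $1\le i\le e$, satisfy $\|\partial_i\|'=O(1)$.
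Indeed $\|\partial_i\|_m=O(1)$ by \eqref{bounded}. Letting $\partial_i$ act on coefficients, we
have $\partial_i\circ\varphi=\sum_j\partial_i(y_j(T))\,\varphi\circ\partial_j$. The matrix here has bounded entries,
and its determinant has constant term $1$. So its inverse is bounded.

\emph{Step 4.} Complete $v$ to a $\|\cdot\|_m$-orthogonal basis $v,w_2,\dots,w_r$ of
$\cH$, and write $v\wedge w_2\wedge\dots\wedge w_r=\lambda\tau$. Consider the $r$-derivation
\[
 W=(\partial_T\circ\varphi)\wedge(w_2\circ\varphi)\wedge\dots\wedge(w_r\circ\varphi).
\]
Since $\partial_T$ has norm $1/\rho'$, we have $\|W\|'\le e^{-\epsilon}\|\lambda\tau\|_m$. The element
$\Lambda=W(y_1,\dots,y_r)$ has constant term $\lambda$, so its norm is at least $|\lambda|_m$.

If $\varphi$ is replaced by $\exp(Tv)$, the same wedge is a multiple of
$\exp(Tv)\circ\tau$, because the flow of $v$ preserves $\cH$. Truncating this
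identity gives
\[
 h(y(T))\,W(y_I)-\Psi_I(y(T))\,\Lambda=O(\theta_1^M)\|\lambda\tau\|_m ,
\]
first at radius $\rho$ and then at radius $\rho'$. By Step 3, it follows that
$\|W-\Lambda\,\varphi\circ\tau\|'=O(\theta_1^M)\|\lambda\tau\|_m$. As $M$ is large, we conclude that
\[
 \|\tau\|'\le e^{-\epsilon}\|\tau\|_m .
\]
Undoing the normalization, Lemma~\ref{psef}(1) gives $\epsilon c_{E_0}d^m\le C_0$. This
is false for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{fol}$]
By Lemma~\ref{vertical}, we can scale $\tau$ so that $\|\tau\|=1$ and, after
reordering, $\tau(u_1,\dots,u_r)=u_1\cdots u_r$. This does not change the constant
$c$ of Lemma~\ref{psef}(2). Now $|J_1|=1$, and so $|g_0|=1$, because
$|\sigma g_0|=|g_0|^d$. After applying a power of $\sigma$, we may assume that $g_0\in\cO^*$
and that all $\tau(u_I)/\prod_{i\in I}u_i$ lie in $\cO$.

The initial forms of these elements, and of the $u_i$, are rational
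functions on the affine cone $C$ over the closure of $\zeta$. On $C$, the map $f$
induces a finite homogeneous map $F$ of degree $d$, whose dynamical degrees
are $1,d,\dots,d^a$. The $r$-derivation $\tau$ induces an $r$-derivation $\bar\tau$ of the
graded ring of $\EE$, and
\[
 \bar\tau(\bar u_I\circ F^m)=\bar J_m^{-1}\cdot\bar\tau(\bar u_I)\circ F^m,
 \qquad\bar J_m^{\,w}=c^m\,(\bar g_0\circ F^m)/\bar g_0 .
\]

By Theorem~\ref{DNT}, there is a smooth repelling periodic point $x\in C$,
say of period $m$, at which $\bar u=(\bar u_1,\dots,\bar u_s)$ is a submersion, the
$\bar\tau(\bar u_I)$ are regular, and $\bar g_0$ and the $\bar u_i$ are invertible. The functions
$\bar u_i\circ F^m$ are algebraic over $\cc(\bar u)$. So $\bar u\circ F^m=\phi\circ\bar u$ near $x$, for a
holomorphic germ $\phi$. The eigenvalues of $D\phi$ at $\bar u(x)$ are among those of
$DF^m(x)$, so they have modulus greater than $1$.

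By the chain rule, the nonzero vector $(\bar\tau(\bar u_I)(x))_I$ is an eigenvector of
$\bigwedge^rD\phi$ with eigenvalue $\bar J_m(x)^{-1}$. Since $\bar J_m(x)^w=c^m$, we get $|c|<1$.
The same argument for $f^{-1}$ gives $|c^{-1}|<1$. This contradiction shows
that $\cH=0$.
\end{proof}

\section{A Height Inequality for Points of Bounded Orbit}\label{ultra}

Let $k_i\supset\overline\qq$ be algebraically closed fields, and let $f_i$ be regular
automorphisms of $\af^n$ over $k_i(t)$, all of degree $d$. Their inverses have
degree at most $d^{n-1}$. We fix a non-principal ultrafilter on the indices;
limits in $i$ and the words ``almost all $i$'' refer to it.

Let $\mathbf k\subset\KK$ be the ultraproducts of the $k_i\subset k_i(t)$. The derivation
$\partial=d/dt$ of $\KK$ has field of constants $\mathbf k$. The $f_i$ define a regular
automorphism $f$ over $\KK$. An object of finite type over $\KK$ is represented
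by a sequence of objects over the $k_i(t)$, which we mark with the index $i$.

Take the ultraproduct of the sets of points of bounded orbit, and let $Z$
be a component of its Zariski closure, of dimension $N\ge1$. It is periodic
and geometrically integral. We replace $f$ by an iterate which fixes $Z$,
and we use the notation of Section~\ref{geom}. Let $\Gamma$ be the set of our
points which are smooth points of $Z$. It is an invariant, Zariski dense
subset of $X(\KK)$, and it is an ultraproduct of sets $\Gamma_i$. Put
$V=H^0(X,L)\subset R$. A basis of $V$ defines a finite morphism from $X$ to a
projective space, birational onto its image.

\begin{lem}\label{descent}
Let $K'$ be a subfield which is algebraically closed in $\KK$. Suppose that
in some basis of $V$, a dense set of points of $X$ and their images under $f$
have projective coordinates in $K'$. Then $X$ and $f$ are defined over $K'$,
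and so is a scalar multiple $(b_l)$ of this basis, as a set of functions.
There is a finite set $S\subset K'$ such that for almost all $i$,
\[
 |b_l(x)|_v\le\max\bigl(1,\max_{s\in S}|s_i|_v\bigr)
 \quad\text{for all $x\in\Gamma_i$ and all places $v$ of $k_i(t)$.}
\]
\end{lem}

\begin{proof}
The image of $X$ and the graph of $f$ have dense sets of $K'$-points, and $X$
is the normalization of this image. The boundary components are the
prime divisors contracted by $f$. So the line spanned by $1\in V$ is algebraic
over $K'$, hence defined over $K'$. This gives the first claim.

Put $\|x\|_v=\max_l(1,|b_l(x)|_v)$. The functions $1,\sigma^pb_l,\sigma^{-q}b_l$ are sections of
$d^pL$ without common zeros. By the Nullstellensatz,
\[
 \|x\|_v^{d^p}\le C_v\max(\|f^p(x)\|_v,\|f^{-q}(x)\|_v),
\]
where $C_v$ has the stated form. Take the supremum over a bounded orbit.
\end{proof}

With $K'=\KK$, the lemma shows that the following integer is finite:
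\[
 \kappa_i=\min_{\text{bases of }V_i}\ \max_{x\in\Gamma_i}h(x).
\]
Our aim is to show that $\kappa_i=0$ for almost all $i$. \emph{Until this is proved
in Proposition~$\ref{zero}$, we assume that $\kappa_i\ge1$.} Put
\[
 \KK_1=\{s\in\KK:\lim h(s_i)/\kappa_i<\infty\},\qquad
 \KK_0=\{s\in\KK:\lim h(s_i)/\kappa_i=0\}.
\]
These fields are algebraically closed in $\KK$, and $\partial\KK_1\subset\KK_1$. We apply
Lemma~\ref{descent} to $\KK_1$ and an optimal basis. From now on $X$, $R$ and $\FF$
are taken over $\KK_1$. A general $\mathbf k$-linear combination of $S$ is an element
$\rho\in\KK_1$ with
\begin{equation}\label{rho}
 |b_l(f^m(x))|_v\le\max(1,|\rho_i|_v)\qquad(x\in\Gamma_i,\ m\in\zz).
\end{equation}

A \emph{model} of a geometrically integral variety $Y$ over $\KK_1$ is a
dominant morphism $\cY\to\cM$ of projective varieties over $\overline\qq$, with
$\overline\qq(\cM)\subset\KK_1$, whose generic fibre is birational to $Y$ over $\KK_1$. We pass
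freely to higher models. For almost all $i$ we get a map $\pp^1_{k_i}\to\cM$. Let
$\cY_i\to\pp^1$ be the main component of the pull-back of $\cY$. If $e=\dim Y$, put
\[
 (D_0\cdots D_e)=\lim_i(D_0\cdots D_e\cdot\cY_i)/\kappa_i
\]
for $\qq$-line bundles $D_j$ on $\cY$. These numbers are finite. We call $D$
\emph{effective} if a fixed positive multiple of $D$ has a nonzero section
on almost all $\cY_i$. Let $M$ be the pull-back of $\cO(1)$ by the function
$(t^{\kappa_i})_i\in\KK_1$. On $\cY_i$ it is the class of $\kappa_i$ fibres.

\begin{lem}\label{siu}
If $P$ and $Q$ are nef and $(P^{e+1})>(e+1)(P^eQ)$, then $P-Q$ is effective.
\end{lem}

\begin{proof}
We may assume that $\cY\to\cM$ is flat and that $P,Q$ are very ample. For large
$m$, the bundles $mP$ and $mP-Q$ have globally generated direct images on $\cM$
and no higher direct images. So they have no higher cohomology on $\cY_i$.
For a general $A\in|Q|$ on $\cY_i$, we get
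\[
 h^0(mP-mQ)\ge h^0(mP)-m\,h^0(A,mP)=\chi(mP)-m\bigl(\chi(mP)-\chi(mP-Q)\bigr).
\]
The polynomial $\chi(\cY_i,mP+lQ)$ has coefficients $O(\kappa_i)$, since it is determined
by the degrees and ranks of the pull-backs of finitely many vector
bundles on $\cM$. So the right side, divided by $\kappa_i$, tends to a polynomial
in $m$ with positive leading coefficient.
\end{proof}

Call an ultrafilter $\mathfrak u$ on $\Gamma$ \emph{generic} if it contains the trace of
every nonempty Zariski open subset of $X_{\KK}$. We fix one; ``most $x$'' refers
to it. Most $x\in\Gamma$ define sections $x_i$ of $\cX_i$, for any given model $\cX$ of $X$.
Put
\[
 \gamma(D)=\lim_{x\to\mathfrak u}\ \lim_i\ \deg(x_i^*D)/\kappa_i .
\]
This is finite, $\gamma(M)=1$, and $\gamma(D)\ge0$ if $D$ is effective. The same
definition applies to any $Y$ with a generic ultrafilter of points of
height $O(\kappa_i)$, the bound being uniform. Lemma~\ref{siu}, with $Q$ a multiple
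of $M$, gives
\begin{equation}\label{zhang}
 (P^{e+1})\le(e+1)(P^eM)\,\gamma(P)\qquad\text{for nef }P.
\end{equation}

Let $L_j$ be $d^{-pj}$ times the pull-back of $\cO(1)$ by
\[
 \psi_j=(1:\rho:\sigma^{pj}b_l:\sigma^{-qj}b_l),
\]
on a model where $\psi_j$ is a morphism. Then $L_j$ is nef, it equals $L$ on the
generic fibre, and $\gamma(L_j)\to0$ by \eqref{rho}.

\begin{lem}\label{equi}
For every line bundle $A$ on a model of $X$,
\[
 \gamma(A)=\lim_j(L_j^NA)/L^N .
\]
In particular $\gamma$ does not depend on $\mathfrak u$, and it is $f$-invariant. For each
rational $c<\gamma(A)$ there is an $l$ such that $lL_j+A-cM$ is effective for all
large $j$.
\end{lem}

\begin{proof}
Let $c<\limsup(L_j^NA)/L^N$, and write $A-cM=A_1-A_2$ with $A_1,A_2$ nef. By
\eqref{zhang} for $L_j+A_1+A_2$, all intersection numbers of these three
classes are bounded independently of $j$. So $P=lL_j+A_1$ satisfies
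\[
 (P^{N+1})-(N+1)(P^NA_2)\ge(N+1)\,l^N\bigl((L_j^NA)-cL^N\bigr)-O(l^{N-1}).
\]
For a fixed large $l$, Lemma~\ref{siu} shows that $lL_j+A-cM$ is effective for
infinitely many $j$. Hence $\gamma(A)\ge c$. Applying this to $\pm A$ gives the
limit, and then the last claim.
\end{proof}

Let $Q$ be a vector bundle on a model of $X$. A subspace or quotient of its
generic fibre over $\FF$ becomes a subbundle or quotient bundle on a higher
model, and we define its degree to be $\gamma(\det)$. This gives slopes $\mu_{\max}$
and $\mu_{\min}$, and Harder--Narasimhan filtrations, in the usual way.

On a smooth model $\gamma$ is a movable curve class. For such a class, $\mu_{\max}$
is additive under tensor products of vector bundles
\cite[Theorem~4.2]{GKP}. Taking the supremum over models, we see that our
$\mu_{\max}$ is additive. By duality, so is $\mu_{\min}$.

\begin{lem}\label{line}
Suppose that for most $x$ we are given a line $\ell_x\subset Q_x$, of uniformly
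bounded height $O(\kappa_i)$, which extends to a subbundle of $x_i^*Q$ of degree
at least $2$. Then $\mu_{\max}(Q)\ge\lambda$, where $\lambda=\lim2/\kappa_i$.
\end{lem}

\begin{proof}
Let $Y$ be the smallest closed subset of the bundle of lines in $Q$ which
contains $(x,\ell_x)$ for most $x$. It is geometrically integral, it is defined
over $\KK_1$, and it dominates $X$. Put $s=\dim Y-N$. Choose models such that
$\pi:\cY\to\cX$ is flat, and choose $A$ on $\cX$ such that $D=\cO(1)+\pi^*A$ is nef. Then
$\gamma(D)\le\gamma(A)-\lambda$.

Apply \eqref{zhang} on $\cY$ to $lL_j+D$. Let $j\to\infty$, using Lemma~\ref{equi}, and then
let $l\to\infty$. If $\beta$ is the degree of $D$ on the fibres of $\pi$, we obtain
\[
 \gamma(D)\ge\frac{\gamma(\pi_*D^{s+1})}{(s+1)\beta}=\lim_m\frac{\mu(\pi_*\cO(mD))}m .
\]
For large $m$, the bundle $\pi_*\cO(mD)$ is a quotient of $(Q^*\otimes A)^{\otimes m}$. So the
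right side is at least $\gamma(A)-\mu_{\max}(Q)$.
\end{proof}

Let $\cE$ be the Lie algebra of derivations of $\FF$ whose restriction to $\KK_1$
lies in $\FF\partial$. It has dimension $N+1$ over $\FF$. Let $\cT\subset\cE$ be the space of
$\KK_1$-linear derivations. Let $\Sigma\subset\FF$ be a finite set which contains $t$ and a
transcendence basis over $\KK_1$. On a suitable model, $\cE$ and $\cT$ extend to
subbundles $\cE_\Sigma$ and $\cT_\Sigma$ of the pull-back of the tangent bundle of
$(\pp^1)^\Sigma$.

At a place $v$, the duals of $x_i^*\cE_\Sigma$ and $x_i^*\cT_\Sigma$ are generated by the $d\beta$
with $\beta\in\Sigma\cup\Sigma^{-1}$ and $|\beta(x_i)|_v\le1$. The next result is the Vojta-type
inequality mentioned in the introduction.

\begin{prop}\label{vojta}
For every $\Sigma$ we have $\gamma(\det\cT_\Sigma^*)\le0$.
\end{prop}

\begin{proof}
We may enlarge $\Sigma$, since this can only lower the slopes of $\cE_\Sigma$ and of
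$\cT_\Sigma$. The derivative of $x$ is the vector $\xi_x\in\cE_x$ given by
$\xi_x(u)=\partial(u(x))$. It defines a map $T_{\pp^1}=\cO(2)\to x_i^*\cE_\Sigma$ which splits the
projection to the coordinate $t$. So $\deg\cT_\Sigma=\deg\cE_\Sigma-\lambda$.

Let $\cG_\Sigma$ be the largest subspace of $\cE_\Sigma$ with $\mu_{\min}\ge\lambda$. Then
$\mu_{\max}(\cE_\Sigma/\cG_\Sigma)<\lambda$. By Lemma~\ref{line}, $\xi_x$ lies in $\cG_\Sigma$ for most $x$. As $\Sigma$
grows, $\cG_\Sigma$ decreases to a fixed space $\cG$, and we assume $\cG_\Sigma=\cG$. By
Lemma~\ref{equi}, $\cG$ is $\sigma$-invariant. Since $\deg\cG\ge\lambda$, it remains to prove
that $\deg(\cE_\Sigma/\cG)\ge0$.

\emph{The space $\cG$ is closed under brackets.} At each place, the
annihilator of $\cG$ in $x_i^*\cE_\Sigma^*$ has a basis of forms $\alpha=d\beta-\sum a_ld\beta_l$. Here
$\beta,\beta_l\in\Sigma\cup\Sigma^{-1}$, the $a_l$ belong to a fixed finite set of ratios of minors,
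and all these functions are integral at that place. For $D,D'\in\cG$,
\[
 \alpha([D,D'])=\sum_l\bigl(D(a_l)D'(\beta_l)-D'(a_l)D(\beta_l)\bigr).
\]
Let $\Sigma'$ contain $\Sigma$ and all these ratios. Then the bracket
$\bigwedge^2\cG_{\Sigma'}\to\cE_\Sigma/\cG$ is regular along $x_i$ for most $x$. Its source has
$\mu_{\min}\ge2\lambda\ge\lambda$, so it vanishes.

\emph{The space $\cG$ has first integrals.} The intersection $\cF=\cG\cap\cT$ is an
invariant foliation on $X$. Its codimension is $c=\dim\cE/\cG$. By
Theorem~\ref{fol}, the ring $R^{\cF}$ of its regular first integrals has
transcendence degree $c$.

Choose $\nabla\in\cG$ with $\nabla t=1$. It preserves the first integrals of $\cF$, and
it commutes with $\sigma$ on them. The poles of the elements of $\nabla R^{\cF}$ form an
invariant hypersurface of $X^\circ$. So $\nabla R^{\cF}\subset R^{\cF}$ by Lemma~\ref{ratio}. Since
$\delta(\nabla P)\le\delta(P)+O(1)$, we have $\delta^\pm(\nabla P)\le\delta^\pm(P)$.

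By Lemma~\ref{north}, $\nabla$ preserves a $\KK_1$-subspace $U\subset R^{\cF}$ of finite
dimension which contains $c$ algebraically independent elements. For most
$x$ we have $\partial(P(x))=(\nabla P)(x)$ for all $P\in U$. Evaluations at suitable such
points form a basis of $U^*$, and $\nabla$ kills the dual basis. So there are
algebraically independent $P_1,\dots,P_c$ which are killed by $\cG$, and
$P_l(x)\in\mathbf k$ for most $x$.

\emph{The degree of $\cE_\Sigma/\cG$.} Add the $P_l$ to $\Sigma$, and let $h_l=P_l^*\cO(1)$, so
that $\gamma(h_l)=0$. The forms $dP_l$ give
\[
 \det(\cE_\Sigma/\cG)^*=\Delta-2\sum h_l,
\]
where $\Delta$ is their degeneracy divisor. On a resolution of $\cX_i$, the bundle
$\cE_\Sigma^*$ maps to the cotangent bundle over $k_i$. By generic smoothness, $\Delta$
misses the general fibre of $(P_l):\cX_i\to(\pp^1)^c$. So the nef curve class
$C_j=L_j^{N-c}h_1\cdots h_c$ satisfies $(\Delta C_j)=0$.

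The number $(MC_j)$ is positive and does not depend on $j$. Also $(L_jC_j)\to0$,
by \eqref{zhang} for $L_j+\sum h_l$. If $\gamma(\Delta)>0$, then Lemma~\ref{equi} makes
$lL_j+\Delta-c'M$ effective for some $c'>0$, some $l$ and all large $j$.
Intersecting with $C_j$ gives a contradiction. Hence $\gamma(\Delta)=0$, and
$\deg(\cE_\Sigma/\cG)=0$.
\end{proof}

\section{Proof of Uniform Boundedness}

We keep the notation of Section~\ref{ultra}. Let $\widetilde X$ be a resolution of $X$,
and put $W_m=H^0(\widetilde X,K_{\widetilde X}+mL)$. We recall the toroidalization theorem
\cite[Theorem~2.1]{AK}: a morphism of projective varieties over $\overline\qq$ with
geometrically integral generic fibre becomes, after birational
modifications of source and target, a toroidal morphism between smooth
varieties with simple normal crossing boundaries.

\begin{lem}\label{adjoint}
Suppose that $W_m\ne0$, where $m\ge1$, and let $\epsilon>0$. There are vector bundles
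$\cW_i$ on $\pp^1$ with generic fibres $W_{m,i}$ and $\deg\cW_i\ge-\epsilon\kappa_i$, such that for
most $x$, evaluation at $x_i$ maps $\cW_i$ onto a line bundle of degree at most
$\epsilon\kappa_i$. This holds for every generic ultrafilter.
\end{lem}

\begin{proof}
Fix a large $j$ and a toroidal model $\cX\to\cM$ on which $\psi_j$ is a morphism.
Represent $L_j$ by the divisor of the coordinate $1$, and put
\[
 \mathcal L=mL_j-m\,d^{-pj}\rho_i^*(\infty)
\]
on $\cX_i$. By \eqref{rho}, this $\qq$-divisor is zero near the section $x_i$. Its
horizontal part is integral.

Let $\pi:\cX_i'\to\pp^1$ be a resolution of $\cX_i$ with normal crossing fibres, and
put $\cW_i=\pi_*\cO(K_{\cX_i'/\pp^1}+\lceil\mathcal L\rceil)$. If $c=\lfloor m\,d^{-pj}h(\rho_i)\rfloor+1$, then $\mathcal L$ plus $c$
fibres is nef and big. Kawamata--Viehweg vanishing gives
$H^1(\pp^1,\cW_i(c-2))=0$. So every summand of $\cW_i$ has degree at least
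$-m\,d^{-pj}h(\rho_i)$. For large $j$ this gives the first claim.

Fix $x$ and a place $v$, with uniformizer $\varpi$. Let $z_l$ be equations of the
boundary components of $\cX$ which pass through $x_i(v)$ and do not dominate
$\cM$, and let $w_l=v(z_l(x_i))$. Make the substitutions $z_l=\varpi^{w_l}z_l'$, with $z_l'$
invertible, and do the same with the boundary of $\cM$. A toroidal morphism
is log smooth, so it becomes smooth after these substitutions.

Pulling back to $\pp^1$, we get a scheme $\mathcal U$ which is smooth over $\pp^1$ near
$v$. It contains the section $x_i$, and it maps birationally to a
neighbourhood of $x_i(v)$ in $\cX_i$. Its relative differentials are generated by
the $d\log z_l$ and by differentials of regular functions on $\cX$. Local
sections of $\cW_i$ at $v$ are regular forms on $\mathcal U$, since $\mathcal L$ is zero there
and regularity of top forms is a birational property.

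We compare these differentials with $\cT_\Sigma^*$. Let $s$ be a local equation of
the boundary of $\cM$, and let $w=v(s)\ge w_l$. Fix a large integer $Q$. By
Dirichlet's theorem there are integers $1\le e\le Q$ and $0\le e'\le Q$ such that
$\beta=z_l^e/s^{e'}$ satisfies $|v(\beta(x_i))|\le w/Q$. As relative forms,
$d(\beta^{\pm1})=\pm e\,\beta^{\pm1}d\log z_l$.

Cover $\cX$ by finitely many affine charts. Let $\Sigma$ contain generators of
their rings, and all possible $\beta$. Then evaluation at $x_i$ sends $\cW_i$, at $v$,
into $\varpi^{-N\lfloor w/Q\rfloor}x_i^*\det\cT_\Sigma^*$. The sum of $w$ over all places is $O(\kappa_i)$,
independently of $x$ and $Q$. Take $Q$ large and apply
Proposition~\ref{vojta}.
\end{proof}

\begin{prop}\label{zero}
We have $\kappa_i=0$ for almost all $i$. Consequently $(Z,f)$ is birationally
conjugate over $\KK$ to a pair defined over $\mathbf k$.
\end{prop}

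\begin{proof}
The second claim follows from the first and from Lemma~\ref{descent} with
$K'=\mathbf k$. So we continue to assume $\kappa_i\ge1$.

Take $m$ so large that $W_m$ generates the direct image of $K_{\widetilde X}+mL$ on $X$.
Let $\Gamma_0$ be the set of $x\in\Gamma$ which satisfy the conclusion of
Lemma~\ref{adjoint} for $m$ and $m+1$, and for $\epsilon=1,\frac12,\frac13,\dots$. Each of these
countably many conditions holds for most $x$, and also for $f(x)$ for most
$x$. An ultraproduct is $\aleph_1$-saturated, so $\Gamma_0\cap f^{-1}(\Gamma_0)$ is Zariski dense.

Let $r=\dim W_m$. Choose $r+1$ points of $\Gamma_0$ whose evaluations form a
projective frame of $\pp(W_m^*)$. In this frame, a ratio of two coordinates of
a point $x\in\Gamma_0$ is a ratio of two products of two evaluation determinants.
By Lemma~\ref{adjoint}, these products are sections of one line bundle, of
degree at most $2(r+1)\epsilon\kappa_i$. Here $\epsilon$ is arbitrary. So $W_m$ has a basis
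$(\eta_l)$ whose ratios take values in $\KK_0$ on $\Gamma_0$. Likewise $W_{m+1}$ has such a
basis $(\eta_l')$.

Since $X$ is normal, $V$ is the space of rational sections of $L$ which
multiply $W_m$ into $W_{m+1}$. Put $U=W_m/\eta_1$ and $U'=W_{m+1}/\eta_1'$. Up to a common
factor,
\[
 V=\{u\in U':uU\subset U'\}.
\]
Evaluating on $\Gamma_0$ turns this condition into linear equations over $\KK_0$.
So $V$ has a basis in which a dense set of points, and their images under
$f$, have coordinates in $\KK_0$.

Now Lemma~\ref{descent}, with $K'=\KK_0$, bounds the height of every point of
$\Gamma_i$ in this basis by $o(\kappa_i)$. This contradicts the minimality of $\kappa_i$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$]
First let $B=\pp^1$. If no constant works, choose for each $i$ a map $f_i$ for
which $C=i$ fails, and form the ultraproduct. The closure of the points of
bounded orbit has finite total degree. Proposition~\ref{zero} applies to
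each of its components of positive dimension. The closure and the
conjugacies are given by finitely many coefficients, so they give sets
of the required kind, of bounded degree, for almost all $f_i$. This is a
contradiction.

In general, choose $t\in K$ with $[K:k(t)]\le g$, and let $f'$ be the Weil
restriction of $f$ to $k(t)$. Over $\overline K$ it is linearly conjugate to the
product of the conjugates of $f$, so it is regular of degree $d$. There is
an equivariant linear projection to $\af^n_K$ which identifies the rational
points of bounded orbit of $f'$ and of $f$. We take the closure of the image
of the set already found for $f'$. It remains to show that the image $Z$ of
an isotrivial subvariety $Z'$ is isotrivial.

Identify $Z'$ birationally with $Z_0\otimes\overline K$, where $Z_0$ and an iterate of the
map are defined over $k$. Let $\mathcal R$ be a component of $Z'\times_ZZ'$ which
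dominates both factors. It is periodic under $f'\times f'$. Suppose that it is
not defined over $k$ in $Z_0\times Z_0$. Since $\overline K/k$ has transcendence degree one,
the smallest $k$-subvariety containing $\mathcal R$ is a periodic variety in which
$\mathcal R$ is a hypersurface. This contradicts Lemma~\ref{ratio} for the regular
automorphism $f'\times f'$.

So all these components are defined over $k$. They define a rational map
over $k$ from $Z_0$ to a Chow variety, with the same general fibres as
$Z'\to Z$. Its image is a model of $Z$ over $k$, on which an iterate of $f$ is
defined over $k$.
\end{proof}

Corollary~\ref{cor} follows from Theorem~\ref{main} and Lemma~\ref{ratio}.

\section{An Example}

For $c\in K^*$, consider
\[
 f_c(x_1,\dots,x_n)=(x_2,\ x_3+x_2^2,\ \dots,\ x_n+x_{n-1}^2,\ cx_1+x_n^2).
\]
The case $c=1$ is the example in \cite{Lee}. Here $d=2$ and $d'=2^{n-1}$. The
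locus $I^+$ is the point $[1:0:\dots:0]$ of $H$, and $I^-$ is the hyperplane
$x_1=0$ of $H$. So $f_c$ is regular, with $(p,q)=(n-1,1)$.

If $c\notin k$, then $f_c$ is not isotrivial. Otherwise a nonzero derivation $\partial$
of $\overline K/k$ would extend to a derivation $\nabla$ of $\overline K(x_1,\dots,x_n)$ which commutes
with some $\sigma^m$. Its poles form a periodic hypersurface, so it has none.
Since the Jacobian of $f_c$ is $\pm c$, the polynomial $u=\sum\partial(\nabla x_l)/\partial x_l$
satisfies $\sigma^mu-u=m\,\partial(c)/c\ne0$. Then the hypersurface $u=0$ has an orbit
of bounded degree, which Lemma~\ref{ratio} forbids.

Corollary~\ref{cor} therefore bounds the number of $K$-rational periodic points
of $f_c$ by $C(n,2,g)$, for all nonconstant $c$ and all curves of gonality at
most $g$.

On the other hand, $f_c\times f_1$ is a regular automorphism of $\af^{2n}$, and every
point of $\{0\}\times\af^n(k)$ has bounded orbit. So the isotrivial subvarieties
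in Theorem~\ref{main} cannot be omitted.

\end{document}
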